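\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\rest}{\,\llcorner\,}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cm}{\boldsymbol{b}}
\DeclareMathOperator{\glob}{glob}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Curv}{Curv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Weyl's principle for singular sets in isotropic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Federer's curvature measures of a set of positive reach depend only on its inner metric. The same holds for arbitrary convex hypersurfaces, which extends Alexandrov's Theorema Egregium to all dimensions. In every isotropic space except the octonionic planes, we show that all invariant curvature measures of such a set, and hence its contact measures and kinematic integrals, are determined by the tensors that the ambient geometry induces on it. As an application we extend the algebra of Hermitian intrinsic volumes to all submanifolds of K\"ahler manifolds.
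\end{abstract}
\maketitle

\section{Introduction}
The tube of small radius $r$ around a compact submanifold $A\subset\R^n$ has volume
\begin{equation}\label{tube}
 \vol(A_r)=\sum_{k=0}^n\omega_{n-k}\,\mu_k(A)\,r^{n-k},
\end{equation}
where $\omega_i$ is the volume of the unit ball of $\R^i$. Weyl \cite{weyl} discovered that the coefficients $\mu_k(A)$ can be computed from the metric of $A$ alone. This fact is known as \emph{Weyl's principle}.

Federer \cite{federer} extended \eqref{tube} to the \emph{sets of positive reach}, a class containing both submanifolds and convex bodies. He showed that $\mu_k(A)$ is the total mass of a signed measure $C_k(A,\cdot)$ on $A$, and proved kinematic formulas for these \emph{curvature measures}. By means of normal cycles, this theory has been carried over to the much larger class of WDC sets, which includes boundaries of convex bodies \cite{pr,fpr}. For subsets of a Riemannian manifold $M$, the measures $C_k$ are defined by embedding $M$ isometrically in a Euclidean space (cf.\ \cite{fu_wannerer}).

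Weyl's principle has not kept pace with these extensions. Its proof rests on the Gauss equation, and a singular set has no curvature tensor in the usual sense. The principle is known for polyhedra \cite{cms} and in the subanalytic and definable categories \cite{fu_sub,bernig_brocker}, where the sets are finite unions of smooth strata. The curvature of a convex hypersurface, or of a set of positive reach, can instead be concentrated on a Cantor set. For convex surfaces in $\R^3$, the intrinsic nature of $C_0$ is a classical theorem of Alexandrov \cite{alexandrov}. For convex hypersurfaces of higher dimension, the results of Lebedeva and Petrunin \cite{lebedeva_petrunin} apply to the measure that corresponds to the scalar curvature. To our knowledge, the question has remained open for the curvatures of higher order, and for Federer's own class of sets.

\bigskip
Our main result settles both cases. We call a compact set $A\subset M$ a \emph{semiconvex hypersurface} if $A=\partial K$ for a closed set $K$ which, near each point of $A$ and in a suitable smooth chart, is the epigraph of a convex function. The boundary of any compact convex set with interior points in a Riemannian manifold is of this type.

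\begin{theorem}\label{mainthm}
Let $A\subset M$ and $A'\subset M'$ be compact subsets of Riemannian manifolds, each of them being a set of positive reach or a semiconvex hypersurface. Let $f\colon U\to U'$ be a homeomorphism between relatively open sets $U\subset A$, $U'\subset A'$ that preserves the lengths of curves. Then
\[
 C_k(A,B)=C_k(A',f(B))
\]
for every $k$ and every Borel set $B\subset U$.
\end{theorem}

No regularity is assumed of $f$, and the dimensions of $M$ and $M'$ may differ. In particular, two intrinsically isometric compact sets in $\R^n$ of reach greater than $r$ have $r$-tubes of the same volume. For convex bodies we get the following Theorema Egregium.

\begin{corollary}\label{egregium}
Let $K,K'\subset\R^n$ be convex bodies with interior points, and let $f\colon U\to U'$ be a length preserving homeomorphism between open subsets of their boundaries. If $0\le k\le n-1$ and $n-1-k$ is even, then $C_k(K,B)=C_k(K',f(B))$ for all Borel sets $B\subset U$.
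\end{corollary}

\bigskip
An \emph{isotropic space} is a Riemannian manifold $M$ with a Lie group $G$ of isometries that is transitive on unit tangent vectors. Its integral geometry is governed by the finite-dimensional space $\calC(M)^G$ of invariant curvature measures. The kinematic integrals \cite{fpr} and the contact measure $\cm$ \cite{solanes} are all given by elements of $\calC(M)^G\otimes\calC(M)^G$. Outside the real space forms, $\calC(M)^G$ is much larger than the span of the $C_k$. We show that Weyl's principle holds for all of it, once the metric is complemented by the other invariant tensors.

\begin{theorem}\label{isothm}
Let $(M,G)$ be an isotropic space, and let $A,A'\subset M$ and $f\colon U\to U'$ be as in Theorem \ref{mainthm}. Assume one of the following.
\begin{enumerate}
\item[(i)] The isotropy group is $O(n)$, $SO(n)$, $U(m)$, $SU(m)$, $Sp(m)$, $G_2$ or $Spin(7)$, and $f^*\tau=\tau$ for every $G$-invariant differential form $\tau$ of $M$.
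\item[(ii)] The isotropy group is $Sp(m)Sp(1)$ with $m\geq2$, and $f$ preserves the three K\"ahler forms and the connection forms of suitable local frames of the quaternionic bundle.
\end{enumerate}
Then $\Psi(A,B)=\Psi(A',f(B))$ for every $\Psi\in\calC(M)^G$ and every Borel set $B\subset U$.
\end{theorem}

The meaning of $f^*\tau=\tau$ on a singular set is explained in Section \ref{background}. In a complex space form, condition (i) just says that $f$ preserves the K\"ahler form. We have not found Theorem \ref{isothm} in the literature even for smooth submanifolds. The closest result is the Weyl principle for K\"ahler manifolds of Bernig, Fu, Solanes and Wannerer \cite{bfsw}, which concerns holomorphic isometric embeddings. They ask whether it extends to a class of manifolds containing all submanifolds of K\"ahler manifolds. Corollary \ref{hermitian} provides such an extension.

The proofs have two independent parts. In the first one we join $A$ to $A'$ through the isometric sets
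\[
 \{(\sqrt{1-t}\,x,\sqrt t\,f(x))\colon x\in A\},
\]
and show that curvature measures stay constant along this path. This requires no curvature tensor. It only uses that the conormal cycle is closed and Lagrangian, and it works for all WDC sets as soon as $f$ and $f^{-1}$ are given by differences of convex functions (Theorem \ref{wdcthm}). In the second part we prove that this regularity of $f$ is automatic for the sets of Theorem \ref{mainthm}. We do not know whether it is automatic for all WDC sets. Nor do we treat the isotropy group $Spin(9)$.

Several ingredients come from elsewhere. Deformations in the product of the two ambient spaces are familiar from discrete geometry (cf.\ \cite{alexander}). The use of Gaussian measures to express intrinsic volumes is close to \cite{taylor}. The algebra of Section \ref{gaussian} is that of the differential gorms of Kochan and \v Severa \cite{gorms}, and its action on forms is related to the Fourier transform of \cite{faifman_wannerer}. The sources of the second part are indicated in Section \ref{regularity}.

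\section{Background}\label{background}
All our arguments are local, so we assume manifolds to be oriented whenever this is convenient.

\subsection{WDC sets}
A function is \emph{DC} if it is locally a difference of two convex functions, and a map is DC if its components are. Compositions of DC maps are DC \cite{hartman}, so the notion makes sense on manifolds. We write $\partial u(x)$ for the Clarke differential.

\begin{definition}[\cite{pr,fpr}]
A compact set $A\subset M$ is \emph{WDC} if it has an \emph{aura}. This is a DC function $u\geq0$ on an open neighborhood $O$ of $A$, with $A=u^{-1}(0)$, for which there is $c>0$ such that $|\xi|\geq c$ whenever $\xi\in\partial u(x)$ and $x\in O\setminus A$.
\end{definition}

If $M$ is embedded in a Euclidean space, with nearest point projection $\Pi_M$, then $u\circ\Pi_M+\dist(\cdot,M)$ is an aura of $A$ in that space.

Positive reach is preserved by diffeomorphisms and smooth embeddings (\cite[4.19]{federer}, \cite{bangert}), and the distance function to a set of positive reach is an aura. A semiconvex hypersurface $A=\partial K$ is WDC too. Indeed, cover it by charts in which $K=\{\sigma_i\leq0\}$, where $\sigma_i=w_i(x^1,\ldots,x^{n-1})-x^n$ with $w_i$ convex, and put $\sigma=\sum\chi_i\sigma_i$ for a partition of unity $\chi_i$. Near $A$, the zero set of $\sigma$ is $A$. At a point of $A$ we have $\partial\sigma\subset\sum\chi_i\,\partial\sigma_i$, and all these covectors are positive on a vector pointing out of $K$. Hence $|\sigma|$ is an aura.

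\subsection{Conormal cycles}
Let $V$ be a vector space of dimension $n$. On $T^*V=V\times V^*$ we use coordinates $(x^i,\xi_i)$, the projection $\pi$ onto $V$, and the form $\alpha=\sum\xi_i\,dx^i$. We need the following results of \cite{fu_ma} and \cite{pr} about a DC function $u$ on an open set $O\subset V$.
\begin{enumerate}
\item[(D1)] There is a unique closed, locally integral $n$-current $\D(u)$ in $O\times V^*$, with bounded support over compact sets, such that $\D(u)\rest d\alpha=0$ and $\D(u)(\phi\,dx^1\wedge\dots\wedge dx^n)=\int_O\phi(x,du_x)\,dx$ for all test functions $\phi$. It is supported in the graph of $\partial u$.
\item[(D2)] $\D(u)$ is the weak limit of the graphs of the differentials of the mollifications of $u$. If $u=u'-u''$ with $u',u''$ convex on a ball, the masses of these graphs over a smaller ball are bounded in terms of $\sup|u'|+\sup|u''|$.
\end{enumerate}
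By uniqueness, $\D$ commutes with diffeomorphisms, and the current of a sum $u(x)+w(y)$ is $\D(u)\times\D(w)$. Uniqueness and the compactness theorem for integral currents also give
\begin{enumerate}
\item[(D3)] If $u_j\to u$ locally uniformly, and the $u_j$ are locally differences of uniformly bounded convex functions, then $\D(u_j)\to\D(u)$ weakly, with locally bounded masses.
\end{enumerate}

The \emph{normal cycle} of a WDC set $A$ with aura $u$ is
\[
 N(A)=\nu_\#\,\partial\big(\D(u)\rest\pi^{-1}A\big),\qquad \nu(x,\xi)=(x,\xi/|\xi|).
\]
It does not depend on the aura. It is also local: if two WDC sets agree in an open set, then their normal cycles agree over that set (cf.\ \cite{pr,fpr}). We will work with its conic version.

\begin{proposition}\label{conic}
There is a unique current $N^*(A)$ in $T^*V$ that is invariant under the positive dilations of $V^*$ and agrees with $\D(u)$ in $\{|\xi|<c\}$. It is the sum of $A\times\{0\}$ and the cone over $N(A)$.
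\end{proposition}
\begin{proof}
The current $D=\D(u)\rest\pi^{-1}A$ agrees with $\D(u)$ in $\{|\xi|<c\}$. The identity $\partial(\D(u)\rest(u\circ\pi))=-\D(u)\rest\alpha$ holds for smooth $u$, and in general by (D2). Hence $\alpha$ equals the tangential differential of $u\circ\pi$ on almost every tangent plane of $\D(u)$, and so it vanishes on almost every tangent plane of $D$. These planes are Lagrangian, and $\alpha$ is the contraction of $d\alpha$ with the radial field $\sum\xi_i\,\partial/\partial\xi_i$. Therefore the radial field is tangent to $D$.

It follows that $\nu_\#(D\rest\{|\xi|\geq r\})=0$. Taking boundaries, we get
\[
 N(A)=\nu_\#\,\partial(D\rest\{|\xi|<r\}),\qquad 0<r<c.
\]
Thus, in $\{0<|\xi|<c\}$ the current $D$ is tangent to the rays and its slices are the dilates of $N(A)$, so it is the cone over $N(A)$. On the zero section, $D$ has multiplicity one almost everywhere in $A$ by (D1), since $du=0$ almost everywhere in $A$.
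\end{proof}

We call $N^*(A)$ the \emph{conormal cycle}. It is closed and Lagrangian, and its mass in $\{|\xi|<R\}$ is $O(R^n)$. Hence it acts on forms that decrease rapidly in $\xi$, and it annihilates their differentials.

\begin{proposition}\label{graphs}
Let $A\subset V$ be WDC and let $F\colon V\to V'$ be a DC map. For $0\leq s\leq1$ the set $\Gamma_s=\{(x,sF(x))\colon x\in A\}$ is WDC. As $s\to0$,
\begin{equation}\label{product}
 N^*(\Gamma_s)\longrightarrow N^*(\Gamma_0)=N^*(A)\times(\{0\}\times V'^*)
\end{equation}
weakly. The mass of $N^*(\Gamma_s)$ over the covectors of length less than $R$ is bounded by a polynomial in $R$ that does not depend on $s$.
\end{proposition}
\begin{proof}
Let $u$ be an aura of $A$ on a bounded neighborhood $O$, with constant $c$. Let $L$ be a Lipschitz constant of $F$ on $O$, take $\varepsilon>0$ with $\varepsilon L<c/2$, and put
\[
 u_s(x,y)=u(x)+\varepsilon|y-sF(x)|.
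\]
Locally there is a convex function $w$ such that $w-\langle z,F\rangle$ is convex for all $|z|\leq1$. Then $|y-sF(x)|+w(x)$ is a supremum of convex functions, so the family $u_s$ satisfies the hypothesis of (D3).

The zero set of $u_s$ is $\Gamma_s$. If $y\neq sF(x)$, every element of $\partial u_s(x,y)$ has second component of length $\varepsilon$. If $y=sF(x)$ and $x\notin A$, every element has first component of length at least $c-\varepsilon L$. Hence the $u_s$ are auras with a common constant. The convergence and the mass bound now follow from (D3) and Proposition \ref{conic}. Finally $\D(u_0)=\D(u)\times\D(\varepsilon|\cdot|)$, and the second factor agrees with $\{0\}\times V'^*$ near the zero section.
\end{proof}

\subsection{Curvature measures}
Let $V$ be Euclidean, with orthonormal coordinates. Federer's curvature measures of a WDC set $A\subset V$ are given by
\begin{equation}\label{steiner}
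 \int_{N^*(A)\cap\pi^{-1}B\cap\{|\xi|\leq r\}}\ \bigwedge_{i=1}^n(dx^i+d\xi_i)=\sum_{k=0}^n\omega_{n-k}\,C_k(A,B)\,r^{n-k}.
\end{equation}
For sets of positive reach this is the local form of \eqref{tube}.

More generally, a \emph{smooth curvature measure} on an $n$-dimensional Riemannian manifold $M$ has the form
\[
 \Psi(A,B)=\int_{N(A)\cap\pi^{-1}B}\beta+\int_{A\cap B}\eta,\qquad \beta\in\Omega^{n-1}(SM),\quad\eta\in\Omega^n(M).
\]
It vanishes on all submanifolds with corners only if $\eta=0$ and $\beta$ lies in the contact ideal (cf.\ \cite[\S2.1]{bfsw}), and then it vanishes on all WDC sets. We write $\calC(M)$ for the space of smooth curvature measures. The functionals $\glob\Psi=\Psi(\cdot,M)$ form the algebra $\V(M)$ of smooth valuations.

We will use the filtration $\calC(M)=\calC_0\supset\dots\supset\calC_n\supset\calC_{n+1}=0$ of \cite[\S3.1]{solanes_wannerer}. Given $x\in M$, let $\Psi_{x,\lambda}$ be the pull-back of $\Psi$ under $y\mapsto\exp_x(\lambda y)$. Then $\Psi\in\calC_k$ if and only if
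\[
 (\Lambda_k\Psi)_x=\lim_{\lambda\to0}\lambda^{-k}\Psi_{x,\lambda}
\]
exists for all $x$. This limit lies in the space $\Curv_k(T_xM)$ of translation-invariant curvature measures of degree $k$, and $\ker\Lambda_k=\calC_{k+1}$.

\subsection{Tensors along a set}
Tensor fields will be smooth and covariant. We say that a tensor field $T$ \emph{vanishes along} a set $X$ if $w^*T=0$ almost everywhere for every Lipschitz map $w$ from a compact subset of some $\R^m$ into $X$. The differential of $w$ is that of any Lipschitz extension, which is well defined almost everywhere.

Given a locally Lipschitz map $f\colon U\to U'$ between subsets of $M$ and $M'$, we write $f^*T'=T$ if the tensor field $T'-T$ on $M\times M'$ vanishes along the graph of $f$. For a smooth map between submanifolds this has the usual meaning.

\section{Gaussian curvature measures}\label{gaussian}
Here we describe curvature measures in a way that makes their dependence on the metric easy to follow.

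For an open set $O\subset V$, let $\calP(O)$ be the supercommutative algebra freely generated over $C^\infty(O)$ by odd variables $\theta^i,\psi^i$ and even variables $v^i$, with $1\leq i\leq n$. Let $\calP_c(O)$ be the ideal of elements with compactly supported coefficients. A monomial has \emph{bidegree} $(a,b)$ if it has degree $a$ in $\theta$ and degree $b$ in $\psi$. The algebra acts on the differential forms of $O\times V^*$ through the supercommuting operators
\[
 \theta^i=dx^i\wedge\,\cdot\,,\qquad \psi^i=\iota_{\partial/\partial\xi_i},\qquad v^i=\mathcal L_{\partial/\partial\xi_i}.
\]
It has two odd derivations
\[
 d_1=\sum_i\Big(\theta^i\frac{\partial}{\partial x^i}+v^i\frac{\partial}{\partial\psi^i}\Big),\qquad
 d_2=\sum_i\Big(\psi^i\frac{\partial}{\partial x^i}-v^i\frac{\partial}{\partial\theta^i}\Big).
\]
For a tensor field $T$ of order $r$ and $\zeta_1,\ldots,\zeta_r\in\{\theta,\psi,v\}$ we put
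\[
 T(\zeta_1,\ldots,\zeta_r)=\sum T_{i_1\ldots i_r}(x)\,\zeta_1^{i_1}\cdots\zeta_r^{i_r}\in\calP(O).
\]
If $b$ is a constant symmetric bilinear form, then
\begin{equation}\label{descent}
 d_1\,b(\theta,\psi)=-b(\theta,v),\qquad d_2\,b(\theta,\psi)=-b(v,\psi),\qquad d_1d_2\,b(\theta,\psi)=-b(v,v).
\end{equation}

Given a scalar product $g$ on $V$, let
\[
 \rho_g=(2\pi)^{-n/2}(\det g)^{-1/2}\,e^{-g^{-1}(\xi,\xi)/2}\,d\xi_1\wedge\dots\wedge d\xi_n
\]
be the Gaussian form on $V^*$ with covariance $g$. For a path of scalar products $g_t$, the heat equation reads
\begin{equation}\label{heat}
 \frac{d}{dt}\rho_{g_t}=\frac12\,\dot g_t(v,v)\,\rho_{g_t}.
\end{equation}

\begin{definition}
The \emph{Gaussian curvature measure} of $p\in\calP(O)$, with respect to $g$, is
\[
 \Phi_p(A,B)=\int_{N^*(A)\cap\pi^{-1}B}p\,\rho_g,
\]
where $A\subset V$ is WDC and $B$ is a relatively compact Borel subset of $O$.
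\end{definition}

Forms of degree other than $n$ have zero integral, so only the terms of $p$ of bidegree $(k,k)$ contribute. In orthonormal coordinates, $\theta^i\psi^i$ replaces $d\xi_i$ by $dx^i$ in $d\xi_1\wedge\dots\wedge d\xi_n$. Hence $g(\theta,\psi)^k/k!$ produces the part of degree $k$ in $dx$ of the integrand in \eqref{steiner}. Integrating in the radial variable gives
\begin{equation}\label{federer_gauss}
 C_k=\frac{(2\pi)^{k/2}}{k!}\,\Phi_{g(\theta,\psi)^k}.
\end{equation}

Now fix $A$, $O$ and $g$, and put
\[
 \langle p\rangle=\int_{N^*(A)}p\,\rho_g\quad\text{for }p\in\calP_c(O),\qquad
 \calI=\{q\in\calP(O)\colon\langle qp\rangle=0\text{ for all }p\in\calP_c(O)\}.
\]
The next proposition takes the place of the Gauss equation.

\begin{proposition}\label{ideal}
The set $\calI$ is an ideal, stable under $d_1$ and $d_2$. If a tensor field $T$ vanishes along $A\cap O$, then $T(\zeta_1,\ldots,\zeta_r)\in\calI$ for all $\zeta_1,\ldots,\zeta_r\in\{\theta,\psi\}$.
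\end{proposition}
\begin{proof}
Since $\langle\cdot\rangle$ vanishes on odd elements, $\calI$ is an ideal graded by parity. By the Leibniz rule, its stability will follow from
\begin{equation}\label{ward}
 \langle d_1p\rangle=\langle d_2p\rangle=0,\qquad p\in\calP_c(O).
\end{equation}
By Cartan's formula, the supercommutator of the exterior derivative with $p$ is $d_1p$. As $d\rho_g=0$, we get $(d_1p)\rho_g=d(p\rho_g)$. This gives $\langle d_1p\rangle=0$, because $N^*(A)$ is closed.

Consider the even derivations
\[
 E=\sum_i\theta^i\frac{\partial}{\partial\psi^i},\qquad E'=\sum_i\psi^i\frac{\partial}{\partial\theta^i}.
\]
The operator $d\alpha\wedge\cdot$ commutes with functions of $x$ and with $\theta^i,v^i$, and its commutator with $\psi^i$ is $-\theta^i$. Since $d\alpha\wedge\rho_g=0$, we have $d\alpha\wedge p\rho_g=-(Ep)\rho_g$. Hence $\langle Ep\rangle=0$, because $N^*(A)$ is Lagrangian.

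The operators $E,E'$ generate a representation of $\mathfrak{sl}_2$ on the finite-dimensional exterior algebra in $\theta,\psi$, in which bidegree $(a,b)$ has weight $a-b$. The sum of its nontrivial irreducible components is spanned by the image of $E$ and by vectors of nonzero weight, and it contains the image of $E'$. As $\langle\cdot\rangle$ vanishes in nonzero weight, we get $\langle E'p\rangle=0$. Since $d_2=E'd_1-d_1E'$, this proves \eqref{ward}.

Suppose now that $T$ vanishes along $A\cap O$. Over $O$, the current $N^*(A)$ is carried by countably many Lipschitz images of compact subsets of $\R^n$, and these project into $A\cap O$. Hence, at almost every point $(x,\xi)$, its tangent plane $L$ is Lagrangian and $T_x$ restricts to zero on $W=d\pi(L)$. So $T_x$ is a sum of tensor products of covectors, each containing a factor $\ell\in V^*$ that vanishes on $W$.

It is thus enough to see that all $n$-forms of the type $\ell(\theta)\beta$ or $\ell(\psi)\beta$ vanish on $L$. The first type is a multiple of $\ell(dx)$, which is zero on $L$. The second is the contraction of an $(n+1)$-form with the vector $(0,\ell)$. This vector is symplectically orthogonal to $L$, so it belongs to $L$, and the contraction vanishes on $L$.
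\end{proof}

\section{Deformation principle}\label{deformation}
Let $T=(T_1,\ldots,T_m)$ stand for a tuple of tensor fields of prescribed orders. A \emph{natural expression} $P$ is a finite expression built from constants and from the symbols $T_a(\zeta_1,\ldots,\zeta_r)$, with $\zeta_i\in\{\theta,\psi\}$, by taking sums and products and applying $d_1,d_2$. Substituting tensor fields on $O$ gives an element $P(T)\in\calP(O)$. The metric may be one of the $T_a$.

\begin{theorem}\label{wdcthm}
Let $A,A'$ be WDC sets in Euclidean spaces $(V,g)$, $(V',g')$. Let $f\colon U\to U'$ be a homeomorphism between relatively open subsets of $A,A'$ such that $f$ and $f^{-1}$ are locally restrictions of DC maps. Let $T,T'$ be tuples of tensor fields defined near $U,U'$, and suppose that
\[
 f^*g'=g,\qquad f^*T'_a=T_a\quad(1\leq a\leq m).
\]
Then, for every natural expression $P$ and every Borel set $B$ relatively compact in $U$,
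\[
 \Phi_{P(T)}(A,B)=\Phi_{P(T')}(A',f(B)).
\]
In particular $C_k(A,B)=C_k(A',f(B))$ for all $k$.
\end{theorem}
\begin{proof}
It is enough to argue near a point $a\in U$. Choose open sets $O\ni a$ and $O'\ni f(a)$, on which $T$ and $T'$ are defined, with $f(A\cap O)=A'\cap O'$. If they are small enough, there are DC maps $F\colon V\to V'$ and $F'\colon V'\to V$ that agree with $f$ on $A\cap O$ and with $f^{-1}$ on $A'\cap O'$. By Proposition \ref{graphs}, the sets
\[
 \Gamma=\{(x,F(x))\colon x\in A\},\qquad \Gamma'=\{(F'(y),y)\colon y\in A'\}
\]
are WDC. Both meet $O\times O'$ in the graph $X$ of $f|_{A\cap O}$, so their conormal cycles agree over $O\times O'$.

For $0<t<1$ we give $V\times V'$ the scalar product $g_t=(1-t)g+tg'$. Let $\langle\cdot\rangle_t$ and $\calI_t$ be the functional and the ideal associated with $\Gamma$, $O\times O'$ and $g_t$. The tensors $T'_a-T_a$ and $b=g'-g$ vanish along $X$. By Proposition \ref{ideal} and \eqref{descent},
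\begin{equation}\label{inideal}
 P(T')-P(T)\in\calI_t,\qquad b(v,v)\in\calI_t.
\end{equation}
Define a signed Radon measure $m_t$ on $X$ by $m_t(\phi)=\langle\phi\,P(T)\rangle_t$ for $\phi\in C_c^\infty(O\times O')$. By \eqref{inideal} and \eqref{heat},
\[
 m_t(\phi)=\langle\phi\,P(T')\rangle_t,\qquad
 \frac d{dt}m_t(\phi)=\frac12\langle b(v,v)\,\phi\,P(T)\rangle_t=0.
\]
So $m=m_t$ does not depend on $t$.

We compute the projection of $m$ to $A\cap O$ by letting $t\to0$. Let $\phi\in C_c^\infty(O)$. As a function on $\Gamma$ it has compact support in $X$. Put $s=\sqrt t$. The map
\[
 (x,y,\xi,\eta)\longmapsto(x,sy,\xi,\eta/s)
\]
carries $N^*(\Gamma)$ to $N^*(\Gamma_s)$ and pulls $\rho_{g'}$ back to $\rho_{tg'}$. Since $\phi\,P(T)$ involves only the variables of $V$,
\[
 m(\phi)=\int_{N^*(\Gamma_s)}\big(\phi\,P(T)\rho_{(1-t)g}\big)\wedge\rho_{g'}.
\]
As $t\to0$ the integrands converge uniformly, with uniform Gaussian decay. Proposition \ref{graphs} gives
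\[
 m(\phi)=\int_{N^*(A)}\phi\,P(T)\rho_g\ \int_{V'^*}\rho_{g'}=\int\phi\ d\Phi_{P(T)}(A,\cdot).
\]
Thus $m$ projects to $\Phi_{P(T)}(A,\cdot)$ on $A\cap O$. Using $\Gamma'$, $P(T')$ and $t\to1$ instead, we see that $m$ projects to $\Phi_{P(T')}(A',\cdot)$ on $A'\cap O'$. As $m$ lives on the graph of $f$, the two measures correspond under $f$. The last assertion follows from \eqref{federer_gauss}.
\end{proof}

Let now $M$ be a Riemannian manifold with tensor fields $T$. Embed $M$ isometrically in a Euclidean space $V$ by Nash's theorem, and extend $T$ to a tubular neighborhood as $\Pi_M^*T$. For WDC sets $A\subset M$ we put
\[
 \Phi_P^{M,T}(A,\cdot)=\Phi_{P(\Pi_M^*T)}(A,\cdot).
\]

\begin{corollary}\label{natural}
$\Phi_P^{M,T}$ is a smooth curvature measure on $M$ and does not depend on the embedding. Theorem \ref{wdcthm} holds for WDC sets in Riemannian manifolds $M,M'$, with $\Phi_P^{M,T}$ and $\Phi_P^{M',T'}$ in place of $\Phi_{P(T)}$ and $\Phi_{P(T')}$.
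\end{corollary}
\begin{proof}
Apply the equality in \eqref{product} in a chart that straightens $M$. It shows that the conormal cycle of $A$ in $V$ is the preimage of its conormal cycle in $M$ under $T^*V|_M\to T^*M$. Integrating $P(\Pi_M^*T)\rho_g$ along the fibers of this map gives a smooth, rapidly decreasing form on $T^*M$. Its integral along the rays and its restriction to the zero section are forms $\beta,\eta$ that define $\Phi_P^{M,T}$. The last assertion follows by embedding $M$ and $M'$. With $f$ the identity, it gives the independence of the embedding.
\end{proof}

\section{Regularity of isometries}\label{regularity}
In this section $A\subset M$ is a compact set of positive reach, or a semiconvex hypersurface $A=\partial K$. We embed $M$ isometrically in a Euclidean space $V$. In the case of positive reach we simply take $M=V$ and $K=A$. We work near a point $a\in A$, and $C$ denotes constants that are uniform in a neighborhood of $a$.

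Near $a$ there is a Lipschitz retraction of $V$ onto $A$. Hence any two nearby points $x,y\in A$ are joined by a shortest path in $A$, of length at most $C|x-y|$. Shortest paths will be parametrized by arc length.

\begin{definition}
A Lipschitz function $\phi$ on a neighborhood of $a$ in $A$ is \emph{inner semiconcave} if there is $C$ such that $(\phi\circ\gamma)''\leq C$, as a distribution, for all shortest paths $\gamma$ near $a$.
\end{definition}

This notion depends only on the inner metric. We will show that linear functions are differences of inner semiconcave functions, and that inner semiconcave functions are DC.

In the hypersurface case, we say that $z\in V$ \emph{points out of} $K$ at $y\in A$ if $\langle z,\nn\rangle>0$ for all outer unit normals $\nn\in T_yM$ of $K$ at $y$. Such vectors exist at each point, and the condition is open in $(y,z)$. The following proposition is a version of Liberman's lemma \cite{liberman}. For sets of positive reach it gives the known $C^{1,1}$ regularity of shortest paths (cf.\ \cite{lytchak}).

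\begin{proposition}\label{liberman}
Let $\gamma$ be a shortest path near $a$ and let $z\in V$. In the hypersurface case, assume that $z$ points out of $K$ at all points of $\gamma$. Then $\langle z,\gamma\rangle''\leq C|z|$. Consequently, near $a$ every linear function is a difference of two inner semiconcave functions.
\end{proposition}
\begin{proof}
We may take $|z|=1$. Near $a$, the set $K$ agrees with a set of reach $R>0$ in $V$. The nearest point projection $\Pi$ onto this set is Lipschitz with constant $R/(R-r)$ within distance $r$ of it \cite[4.8(8)]{federer}.

Let $Z$ be the tangential part of $z$ along $M$, with flow $\varphi_s$. Given a smooth function $\eta\geq0$ with compact support in the interior of the parameter interval, put $\gamma_s(t)=\varphi_{s\eta(t)}(\gamma(t))$ for small $s\geq0$.

The curve $\Pi\circ\gamma_s$ lies in $A$. This is clear if $K=A$. In the hypersurface case, the assumption on $z$ shows that $\gamma_s$ avoids the interior of $K$ in $M$. If $y\in M$ is close to $K$ and $\Pi(y)$ lies in that interior, then $y-\Pi(y)$ is normal to $M$, which forces $y=\Pi(y)$. So $\Pi\circ\gamma_s$ avoids the interior too.

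Since $\dist(\gamma_s(t),K)\leq s\eta(t)$, we have almost everywhere
\[
 |(\Pi\circ\gamma_s)'|\leq(1+Cs\eta)\,|\gamma_s'|\leq1+s\big(\eta'\langle z,\gamma'\rangle+C\eta\big)+O(s^2).
\]
As $\gamma$ is shortest, $\int(\eta'\langle z,\gamma'\rangle+C\eta)\,dt\geq0$. This is the required inequality.

For the last statement in the hypersurface case, take $z_0$ pointing out of $K$ at $a$, and write $z=(z+\lambda z_0)-\lambda z_0$ with $\lambda$ large.
\end{proof}

For the inner distance function of a convex hypersurface in $\R^n$, the next result is due to Rataj and Zaj\'\i\v cek \cite{rataj_zajicek}. The idea of comparing inner and outer midpoints comes from their work.

\begin{proposition}\label{innerDC}
Near $a$, every inner semiconcave function $\phi$ is the restriction of a DC function on $V$.
\end{proposition}
\begin{proof}
If $p$ is the midpoint of a shortest path from $y_1$ to $y_2$, then
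\begin{equation}\label{midpoint}
 \phi(y_1)+\phi(y_2)-2\phi(p)\leq C|y_1-y_2|^2.
\end{equation}

\emph{Sets of positive reach.} Extend $\phi$ to an $L$-Lipschitz function on $V$, and fix $x\in A$ near $a$. The tangent cone $W$ of $A$ at $x$ is convex, and $\dist(x+tz,A)=o(t)$ for $z\in W$ \cite[4.8(12)]{federer}. Choose $t_j\downarrow0$ such that the functions $z\mapsto(\phi(x+t_jz)-\phi(x))/t_j$ converge locally uniformly to a function $\phi_0$.

Shortest paths satisfy $|\gamma''|\leq C$ by Proposition \ref{liberman}. Hence, for $z_1,z_2\in W$, the midpoint of a shortest path from $\Pi(x+t_jz_1)$ to $\Pi(x+t_jz_2)$ is $x+t_j(z_1+z_2)/2+o(t_j)$. By \eqref{midpoint}, $\phi_0$ is concave on $W$. Since $\phi_0(0)=0$ and $\phi_0\leq L|\cdot|$, the separation theorem gives a linear function $\ell_x$ of norm at most $L$ with $\phi_0\leq\ell_x$ on $W$.

Let $\gamma$ be a shortest path of length $l$ from $x$ to a nearby point $y\in A$. The right derivative of $\phi\circ\gamma$ at $0$ is $\phi_0(\gamma'(0))$, and $|y-x-l\gamma'(0)|\leq Cl^2$. Therefore
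\[
 \phi(y)\leq\phi(x)+l\,\phi_0(\gamma'(0))+Cl^2\leq\phi(x)+\ell_x(y-x)+C|y-x|^2.
\]
The infimum over $x$ of the right hand side is a function of $y\in V$ that agrees with $\phi$ on $A$ near $a$. It is the sum of $C|y|^2$ and a concave function.

\medskip
\emph{Semiconvex hypersurfaces.} Near $a$, the set $A$ is parametrized by $Y(x)=\kappa(x,w(x))$, where $\kappa$ is a smooth parametrization of $M$ and $w$ is a Lipschitz convex function on a ball of $\R^{m}$, $m=\dim M-1$. We may assume $m\geq1$. Fix a point $x$ and a unit vector $e$. For $\varepsilon>0$ put
\[
 y=Y(x),\qquad y_\pm=Y(x\pm\varepsilon e),\qquad \Delta=w(x+\varepsilon e)+w(x-\varepsilon e)-2w(x)\geq0.
\]
Let $q=(y_++y_-)/2$, and let $p$ be the midpoint of a shortest path from $y_-$ to $y_+$. Taylor's formula for $\kappa$ gives $|q-y|\leq C(\Delta+\varepsilon^2)$.

Call $(x,e)$ \emph{good} if $w$ is differentiable at $x$, or if the restriction of $w$ to the line $x+\R e$ has a corner at $x$. We claim that in this case
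\begin{equation}\label{claim}
 |p-y|\leq C(\Delta+\varepsilon^2)
\end{equation}
for all sufficiently small $\varepsilon$. How small may depend on $(x,e)$, but $C$ does not.

Suppose first that $w$ is differentiable at $x$, and let $\nn$ be the unique outer unit normal at $y$. The vectors $\nn+z$, with $z\perp\nn$ and $|z|\leq1$, all point out of $K$ in a common neighborhood of $y$. For small $\varepsilon$ our path lies in this neighborhood, and Proposition \ref{liberman} gives $\langle\nn+z,q-p\rangle\leq C\varepsilon^2$. Writing $\top$ for the component orthogonal to $\nn$, this means
\[
 |(p-q)^\top|\leq\langle p-q,\nn\rangle+C\varepsilon^2.
\]
By differentiability, $|\langle p-y,\nn\rangle|\leq|p-y|/4$ for small $\varepsilon$. Hence
\[
 |p-y|\leq|(p-y)^\top|+|\langle p-y,\nn\rangle|\leq\tfrac12|p-y|+2|q-y|+C\varepsilon^2,
\]
and \eqref{claim} follows.

Suppose next that there is a corner, so that $j=\lim_{\varepsilon\to0}\Delta/\varepsilon>0$. By convexity $\Delta\geq j\varepsilon$. The vectors $z_\pm=\lim(y_\pm-y)/\varepsilon$ satisfy $|z_++z_-|\leq Cj$. Comparing with the image of the straight segment, the length $l$ of our path is at most $\varepsilon(|z_+|+|z_-|)+o(\varepsilon)$. Since $|p-y_\pm|\leq l/2$, the parallelogram law gives
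\begin{align*}
 4|p-q|^2\leq l^2-|y_+-y_-|^2&\leq\varepsilon^2\big((|z_+|+|z_-|)^2-|z_+-z_-|^2\big)+o(\varepsilon^2)\\
 &\leq\varepsilon^2|z_++z_-|^2+o(\varepsilon^2).
\end{align*}
Thus $|p-q|\leq Cj\varepsilon\leq C\Delta$ for small $\varepsilon$, and \eqref{claim} follows again.

By \eqref{midpoint} and \eqref{claim}, for good $(x,e)$ and small $\varepsilon$ we have
\[
 \phi(y_+)+\phi(y_-)-2\phi(y)\leq C(\Delta+\varepsilon^2).
\]
So, with this constant, the function $H=\phi\circ Y-Cw-C|x|^2$ satisfies
\[
 H(x+\varepsilon e)+H(x-\varepsilon e)<2H(x).
\]
If $(x,e)$ is good for all $x$ in a segment of direction $e$, then no sum of $H$ and an affine function has an interior minimum on a subsegment. Hence $H$ is concave on that segment.

It remains to see that there are enough such segments. The set $\Sigma$ where $w$ is not differentiable has $\sigma$-finite $\mathcal H^{m-1}$-measure \cite[\S2.2]{schneider}. For $x\in\Sigma$, the pair $(x,e)$ fails to be good only if all subgradients of $w$ at $x$ agree on $e$, which confines $e$ to a proper subspace. By Fubini's theorem, for almost every $e$ the set of $x$ with $(x,e)$ not good is $\mathcal H^{m-1}$-null. Almost every line of direction $e$ misses this set. By continuity $H$ is concave, so $\phi\circ Y$ is DC. Since $Y^{-1}$ is the restriction of a smooth map, the proof is complete.
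\end{proof}

We can now prove the first two results of the introduction.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Embed $M,M'$ isometrically in Euclidean spaces. Locally, $f$ is an isometry of the inner metrics of $A$ and $A'$. Hence it is locally bi-Lipschitz and preserves inner semiconcavity. By Proposition \ref{liberman} applied to $A'$, each component of $f$ is locally a difference of inner semiconcave functions on $A$. By Proposition \ref{innerDC}, $f$ is locally the restriction of a DC map. The same applies to $f^{-1}$.

Let $w$ be a Lipschitz map from a compact subset of $\R^m$ into $U$. Using a Lipschitz retraction, we can extend it locally to a Lipschitz map from an open set into $U$. As $f$ preserves lengths, $|\partial_e(f\circ w)|=|\partial_ew|$ almost everywhere for each $e\in\R^m$. By polarization $f^*g'=g$. Theorem \ref{wdcthm} now gives the result for $B$ relatively compact in $U$. The general case follows because the measures are finite.
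\end{proof}

\begin{proof}[Proof of Corollary \ref{egregium}]
For $k\leq n-1$ we have
\[
 C_k(\partial K,\cdot)=\big(1+(-1)^{n-1-k}\big)\,C_k(K,\cdot).
\]
This is clear if $\partial K$ is smooth. In general, place the origin inside $K$ and let $\|\cdot\|_K$ be its gauge function. The identity follows by smooth approximation, applying (D3) to the auras $\big|\|x\|_K-1\big|$ and $\max(\|x\|_K-1,0)$. Now use Theorem \ref{mainthm}.
\end{proof}

\section{Invariant curvature measures}\label{invariant}
To deduce Theorem \ref{isothm} we show that every invariant curvature measure comes from a natural expression. We begin with the flat case.

\begin{proposition}\label{flat}
Let $H\subset O(V)$ be a compact group that is transitive on the unit sphere. Every $\Psi\in\Curv_k(V)^H$ equals $\Phi_p$ for some $H$-invariant $p\in\calP(V)$ of bidegree $(k,k)$ with constant coefficients.
\end{proposition}
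\begin{proof}
For $k=n$ this follows from \eqref{federer_gauss}. For $k<n$, averaging shows that $\Psi$ is given by a translation-invariant form $\beta$ on $V\times S^{n-1}$, of degree $k$ in $dx$, which is $H$-invariant up to the orientation character. Its coefficients are $H$-finite functions on the sphere. By transitivity, the isotypic components of $L^2(S^{n-1})$ are finite-dimensional, and so they consist of polynomials. Hence $\beta$ is the restriction of a finite sum $\sum_j\beta_j$ of polynomial forms, where $\beta_j$ is homogeneous of degree $j\geq0$ under the dilations of $V^*$.

With $r=|\xi|$ we have $r\,dr\wedge\beta_j=r^{j+1}dr\wedge\nu^*\beta_j$. By Proposition \ref{conic}, there are constants $c_j$ such that $\Psi$ is obtained by integrating
\[
 e^{-r^2/2}\,r\,dr\wedge\sum_jc_j\beta_j
\]
over the conormal cycle. Every polynomial multiple of the Gaussian is a linear combination of its derivatives. So this form is $p\rho_g$ for some $p$ of bidegree $(k,k)$ with constant coefficients. Finally we average $p$ over $H$.
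\end{proof}

\begin{proof}[Proof of Theorem \ref{isothm}]
Fix $x\in M$, and let $H$ be the isotropy group acting on $T_xM$.

\emph{Case} (i). Let $T$ consist of the metric $g$ and a basis of the $G$-invariant differential forms. By the first fundamental theorem of invariant theory, every $H$-invariant multilinear form on $T_xM$ is a linear combination of products of $g$ and invariant alternating forms. For the classical groups see \cite{weyl_groups}, and for $G_2$ and $Spin(7)$ see \cite{schwarz}.

Every $H$-invariant polynomial in $\theta,\psi,v$ is obtained by substituting these variables into invariant multilinear forms. An alternating form $\tau$ gives zero if $v$ is substituted twice. If $\tau$ has constant coefficients and $\zeta_i\in\{\theta,\psi\}$, then $\tau(v,\zeta_2,\ldots,\zeta_r)$ is a nonzero multiple of $d_1\tau(\psi,\zeta_2,\ldots,\zeta_r)$. Together with \eqref{descent}, this shows that every invariant $p$ of bidegree $(k,k)$ equals $P(T_x)$, where $P$ is a polynomial in the natural expressions
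\begin{equation}\label{generators}
\begin{gathered}
 g(\theta,\psi),\qquad d_1g(\theta,\psi),\qquad d_2g(\theta,\psi),\qquad d_1d_2g(\theta,\psi),\\
 \tau(\zeta_1,\ldots,\zeta_r),\qquad d_1\tau(\psi,\zeta_2,\ldots,\zeta_r).
\end{gathered}
\end{equation}
We may assume that each monomial of $P$ has bidegree $(k,k)$ on constant tensors.

The curvature measure $\Phi_P^{M,T}$ is $G$-invariant by Corollary \ref{natural}. We claim that
\begin{equation}\label{symbol}
 \Phi_P^{M,T}\in\calC_k,\qquad(\Lambda_k\Phi_P^{M,T})_x=\Phi_p.
\end{equation}
Embed $M$ in $V$ with $x=0$. When $d_1$ or $d_2$ acts on a coefficient, it raises the number of odd variables by one. Otherwise it lowers this number by one. Hence $P(\Pi_M^*T)=p_0+p_1$, where $p_0$ has bidegree $(k,k)$ and involves no derivatives of the coefficients, while all terms of $p_1$ have more than $2k$ odd variables. At the origin, $p_0$ is the polynomial $p$ in the variables tangent to $M$.

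Since conormal cycles are conic, the homothety $y\mapsto\lambda y$ acts on them through $(y,\xi)\mapsto(\lambda y,\xi)$. It therefore pulls $\Phi_q$ back to the Gaussian curvature measure of $q(\lambda y,\lambda\theta,\psi,v)$. The terms of $p_1$ that contribute have bidegree $(j,j)$ with $j>k$. So, after division by $\lambda^k$, the pull-backs of $\Phi_{p_0+p_1}$ converge to $\Phi_p$ on $V$. At the same time, the embeddings $y\mapsto\lambda^{-1}\exp_x(\lambda y)$ converge smoothly to the inclusion of $T_xM$. By \eqref{product}, the restriction of $\Phi_p$ to $T_xM$ is the Gaussian curvature measure of $p$ in $T_xM$. By homogeneity of $M$, this proves \eqref{symbol}.

Let now $\Psi\in\calC_k$ be $G$-invariant. By Proposition \ref{flat} we have $(\Lambda_k\Psi)_x=\Phi_p$ for some invariant $p$. By \eqref{symbol} and invariance, $\Psi-\Phi_P^{M,T}\in\calC_{k+1}$. It follows by descending induction on $k$ that the measures $\Phi_P^{M,T}$ span $\calC(M)^G$. We saw in the proof of Theorem \ref{mainthm} that $f$ and $f^{-1}$ are locally restrictions of DC maps and that $f^*g=g$. So Corollary \ref{natural} applies and gives the result.

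\medskip
\emph{Case} (ii). A local oriented orthonormal frame of the quaternionic bundle determines K\"ahler forms $\Omega=(\Omega_1,\Omega_2,\Omega_3)$ and an $\mathfrak{so}(3)$-valued connection form $\vartheta$, with $\nabla\Omega+\vartheta\otimes\Omega=0$. The hypothesis is that, near each point of $U$ and near its image, frames can be chosen so that $f$ preserves $T=(g,\Omega,\vartheta)$.

Replace the second line of \eqref{generators} by the triples
\[
 \Omega(\zeta_1,\zeta_2),\qquad \big(d_1+\vartheta(\theta)\big)\,\Omega(\psi,\zeta_2).
\]
Under a change of frame $\Omega\mapsto R\Omega$, where $R$ is a function with values in $SO(3)$, each triple is multiplied by $R$. Hence, if $P$ is an $SO(3)$-invariant polynomial in these expressions and those of the first line, then $\Phi_P^{M,T}$ does not depend on the frame. It is thus defined on all of $M$, and it is $G$-invariant by Corollary \ref{natural}.

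Every $Sp(m)Sp(1)$-invariant $p$ is the value of such a $P$ for constant $g,\Omega$ and $\vartheta=0$. This follows from the case of $Sp(m)$ by averaging over $SO(3)$. The terms with $\vartheta$ have additional odd variables, so \eqref{symbol} remains true. The proof ends as before.
\end{proof}

The contact measure of \cite{solanes} is an element of $\calC(M)^G\otimes\calC(M)^G$, so it can be evaluated on WDC sets. By \cite{fpr}, the kinematic formulas hold for these sets. Theorem \ref{isothm} therefore gives the following.

\begin{corollary}\label{contact}
In the situation of Theorem \ref{isothm}, let $D\subset M$ be WDC. Then
\[
 \cm(A,B,D,\cdot)=\cm(A',f(B),D,\cdot)
\]
for all Borel sets $B\subset U$. If moreover $U=A$ and $U'=A'$, then
\[
 \int_G\chi(A\cap hD)\,dh=\int_G\chi(A'\cap hD)\,dh.
\]
\end{corollary}

We finish with the Hermitian application. The algebra $\Val^{U(m)}$ of unitarily invariant valuations on $\C^m$ is generated by two elements $t,u$ of degrees $1,2$. By \cite{hig}, the valuation $t^{k-2q}u^q$ is even, and its Klain function is a nonzero multiple of
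\begin{equation}\label{klain}
 E\longmapsto\big|\Omega^q|_E\big|^2,\qquad\dim E=k.
\end{equation}
Here $\Omega$ is the K\"ahler form, and the factor does not depend on $m$. Up to normalization, \eqref{klain} is the $q$-th elementary symmetric function of the squared cosines of the K\"ahler angles of $E$.

\begin{corollary}\label{hermitian}
To every Riemannian manifold $(M,g)$ with a closed $2$-form $\Omega$ one can assign a homomorphism of algebras $\R[t,u]\to\V(M)$, in such a way that these homomorphisms commute with pull-back under all embeddings that preserve $g$ and $\Omega$. For $M=\C^m$ one obtains the standard map onto $\Val^{U(m)}$.
\end{corollary}
\begin{proof}
Consider the natural expressions
\[
 P_{k,q}=g(\theta,\psi)^{k-2q}\,\Omega(\theta,\theta)^q\,\Omega(\psi,\psi)^q.
\]
On $\C^m$, the valuation $\glob\Phi_{P_{k,q}}$ is even and of degree $k$. On a $k$-dimensional subspace $E$, its density is a constant multiple of the coefficient of $\theta^1\psi^1\cdots\theta^k\psi^k$ in $P_{k,q}|_E$, in orthonormal coordinates. This is \eqref{klain}, up to a nonzero factor depending only on $k,q$. Even valuations are determined by their Klain functions \cite{klain}, so $t^{k-2q}u^q=c_{k,q}\glob\Phi_{P_{k,q}}$ with $c_{k,q}$ independent of $m$.

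On $M$ we send $t^{k-2q}u^q$ to $c_{k,q}\glob\Phi^{M,(g,\Omega)}_{P_{k,q}}$. This linear map commutes with pull-backs by Corollary \ref{natural}. Its multiplicativity is a local question. It is also unaffected if $\Omega$ is replaced by $\varepsilon\Omega$ with $\varepsilon>0$, since this amounts to the substitution $u\mapsto\varepsilon^2u$.

On a small relatively compact open set, write $\Omega=\sum da_j\wedge db_j$ by the Poincar\'e lemma. For small $\varepsilon$ the tensor $g-\varepsilon\sum(da_j^2+db_j^2)$ is a Riemannian metric. Let $J$ be an isometric embedding of it in a real Euclidean space. Then $J$ and the complex functions $\sqrt\varepsilon\,(a_j+\sqrt{-1}\,b_j)$ together define an embedding in some $\C^m$ that induces $g$ and $\varepsilon\Omega$. The pull-back of valuations under an embedding is multiplicative \cite{alesker}, and the result follows.
\end{proof}

\end{document}
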